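\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\hd}{\hat{\delta}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lct}{lct}
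\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title[K-semistable reduction in one step]{Relative stability thresholds in the optimal range and K-semistable reduction in one step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Blum, Liu, Xu and Zhuang attached thresholds $\delta_t$ to a family of $n$-dimensional log Fano pairs over a DVR, and showed that for small rational $t>0$ a divisor computing $\delta_t$ improves an unstable special fiber. We treat every real $t$ with $\delta_t<\frac{n+1}{n}$, over any residue field of characteristic zero. In this range $\delta_t$ is piecewise linear, and it is computed by a divisor over the special fiber until it becomes constant. Each such divisor induces a family of log Fano pairs whose special fiber has stability threshold at least $\min\{\delta_t,n+1-n\delta_t\}$. Both the range and the bound are optimal. One value of $t$ gives K-semistable reduction with no iteration. The proof does not use higher rank finite generation.
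\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In characteristic zero, K-polystable log Fano pairs with fixed numerical invariants form a projective moduli space. The properness of this space amounts to the following reduction theorem.

\begin{thm}[\cite{LXZ22}]\label{t:reduction}
A K-semistable log Fano pair over the fraction field of a DVR extends, after an extension of DVRs, to a family of log Fano pairs with K-semistable special fiber.
\end{thm}

Some extension to a family of log Fano pairs exists by \cite{LX14}, so the problem is to pass from an arbitrary family to a best one. The first proof does this with a $\Theta$-stratification \cite{BHLLX21,AHLH23}. A second proof, due to Blum, Liu, Xu and Zhuang \cite{BLXZ25}, improves the special fiber repeatedly. Both rest on finite generation for valuations of higher rational rank \cite{LXZ22,XZ25}. In this paper we find the optimal range for the construction of \cite{BLXZ25}, and show that it reaches the best family in a single step.

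\subsection{Improving the special fiber}
Let $R\supset\bQ$ be a DVR with uniformizer $\pi$, fraction field $K$ and residue field $k$. Put $C=\Spec R$ and $C_d=\Spec R[\pi^{1/d}]$. For a family of log Fano pairs $(X,B)\to C$, the relative stability threshold of \cite{BLXZ25} is
\[
\delta_t=\delta_t(X,B)=\inf_v\frac{A_{X,B+(1-t)X_0}(v)}{S(v)}.
\]
Here $v$ runs through the valuations on $X$ with finite log discrepancy and $S(v)>0$, and $S$ is the relative $S$-invariant recalled in Section \ref{ss:invariants}. We use this formula for all real $t\ge0$, although the boundary is not effective for $t>1$. One has $\delta_0=\delta(X_0,B_0)$.

Suppose that $k$ is algebraically closed and $\delta_0<\min\{1,\delta(X_K,B_K)\}$. The main theorem of \cite{BLXZ25}, Theorem 1.2 there, gives an $\ve>0$ such that for rational $t\in(0,\ve)$ the threshold $\delta_t$ is computed by a divisor, and any such divisor induces, after a base change, a family with $\delta(X'_0,B'_0)>\delta_0$. Their proof shows that $\delta(X'_0,B'_0)\ge\delta_t$. The number $\ve$ comes from the continuity of $\delta_t$ at $0$ and from the ACC for log canonical thresholds. Theorem \ref{t:reduction} then follows by iteration.

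\subsection{The optimal range}
We call a prime divisor over $X$ \emph{vertical} if its center lies in $X_0$. Let $\widehat K$ be the completion of $K$, and set
\[
\hd=\delta(X_{\widehat K},B_{\widehat K}),\qquad t_\infty=\inf\{t\ge0\mid \delta_t=\hd\}\in[0,\infty].
\]
The function $\delta_t$ is nondecreasing and at most $\hd$ (Lemma \ref{l:legendre}). Our main result makes no assumption on the residue field or on the stability of either fiber.

\begin{thm}\label{t:main}
Let $(X,B)\to C$ be a family of log Fano pairs of relative dimension $n\ge1$ over the spectrum of any DVR containing $\bQ$.
\begin{enumerate}
\item For every $0<\gamma<\frac{n+1}{n}$ there are finitely many vertical divisors $E_i$, with $S(E_i)\in\bQ_{>0}$, such that for all real $t\ge0$
\[
\min\{\gamma,\delta_t\}=\min\Big\{\gamma,\ \hd,\ \min_i\frac{A_{X,B+(1-t)X_0}(E_i)}{S(E_i)}\Big\}.
\]
In particular, $t_\infty$ is finite if $\hd<\frac{n+1}{n}$. If $t>0$ and $\delta_t<\frac{n+1}{n}$, then $\delta_t$ is computed by a vertical divisor if and only if $t\le t_\infty$.
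\item Suppose that $\delta_t<\frac{n+1}{n}$. Let $E$ be any vertical divisor computing $\delta_t$, and put $d=\ord_E(X_0)$. Then $(X_K,B_K)\times_KK(\pi^{1/d})$ extends to a family of log Fano pairs $(X',B')\to C_d$ such that $\ord_{X'_0}$ restricts to $\ord_E$ and
\[
\delta(X'_0,B'_0)\ge\min\{\delta_t,\ n+1-n\delta_t\}.
\]
\end{enumerate}
\end{thm}

Under the hypothesis of \cite{BLXZ25} on the thresholds, we can therefore increase $t$ until the special fiber is as stable as the generic one.

\begin{cor}\label{c:onestep}
Suppose that $\delta(X_0,B_0)<\gamma_*:=\min\{1,\delta(X_K,B_K)\}$. Then there is a least $t_*>0$ with $\delta_{t_*}=\gamma_*$. For every real $t\in(0,t_*]$, some vertical divisor computes $\delta_t$, and the family induced by any such divisor satisfies
\[
\delta(X'_0,B'_0)\ge\delta_t>\delta(X_0,B_0).
\]
For $t=t_*$ it satisfies $\min\{1,\delta(X'_0,B'_0)\}=\gamma_*$. If $(X_K,B_K)$ is K-semistable, then $t_*$ is rational and this last special fiber is K-semistable.
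\end{cor}

Together with \cite{LX14}, this proves Theorem \ref{t:reduction}, and so the properness of the K-moduli space, without higher rank finite generation. Neither the bound nor the range in Theorem \ref{t:main}(2) can be improved, in any dimension.

\begin{prop}\label{p:sharp}
For every $n\ge1$ and every rational $\gamma\in(0,\frac{n+1}{n}]$ there are a family of log Fano pairs over $\mathbb{C}[\![\pi]\!]$ of relative dimension $n$ with $\delta(X_0,B_0)<1<\delta(X_K,B_K)$, a rational $t>0$ with $\delta_t=\gamma$, and a vertical divisor $E$ computing $\delta_t$, such that the following holds.
\begin{enumerate}
\item If $\gamma<\frac{n+1}{n}$, then equality holds in Theorem \ref{t:main}(2).
\item If $\gamma=\frac{n+1}{n}$, then $E$ does not come from a family of log Fano pairs over any finite base change of $C$. Moreover, $E$ is the only divisor computing $\delta_s$ for $s$ slightly larger than $t$.
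\end{enumerate}
\end{prop}

We make no claim about the existence of divisorial minimizers when $\delta_t\ge\frac{n+1}{n}$.

\subsection{Proof of the main theorem}
We normalize vertical valuations by $v(\pi)=1$ and write $A=A_{X,B+X_0}$. Computing $\delta_t$ is then the same as minimizing $A-\gamma S$ for $\gamma=\delta_t$.

\subsubsection{Extension induced by a minimizer}
The function $S$ is a determinant, so it changes in a simple way when the model changes. If $A^v$ and $S^v$ denote the invariants of the model attached to $v$, then
\[
(A^v-\gamma S^v)(w)=(A-\gamma S)(w)-(A-\gamma S)(v)+(1-\gamma)\phi(w),
\]
where $0\le\phi\le(n+1)S^v$. For a minimizer $v$ this gives the bound in Theorem \ref{t:main}(2). The identity takes the place of the convergence analysis in \cite[Section 5]{BLXZ25}.

\subsubsection{Existence of a minimizer}
The same identity holds for the finite level invariants $S_m$. We show that $A-\gamma S_m$ has divisorial minimizers. The special fibers that they induce satisfy a stability bound at the single level $m$, and we deduce that they are $\ve$-lc with $\ve$ independent of $m$. By Birkar's boundedness theorem, all these minimizers are then given by weights in one fixed projective embedding. The possible weights are cut into polyhedra on which $A$ and $S$ are affine and whose vertices have bounded denominators. A theorem of Pas shows that finitely many vertices suffice.

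\subsection{Related work}
Several ideas below are adapted from earlier papers. The comparison of two models through their filtrations goes back to \cite{BX19}. That a divisor computing $\delta\le1$ gives a degeneration with the same threshold is due to \cite{BLZ22}. We use bases compatible with two filtrations as in \cite{AZ22}, and the constant $\frac{n+1}{n}$ enters as it does in \cite{LXZ22}. Lemma \ref{l:equivariant} is a finite level form of Zhuang's theorem \cite{Zhu21}, proved with ideas from \cite{XZ21} and \cite{Kem78}. The polyhedra of Section \ref{ss:weights} refine cells of the Gr\"obner complex \cite[Section 2.5]{MS15}, and a related argument for test configurations appears in \cite{BHLLX21}. That a root of $\pi$ suffices for K-semistable reduction was deduced from properness in \cite{BIS25}. For a different simplification of the finite generation step, see \cite{Che25}. For a recent study of Fano degenerations through CM minimization and non-Archimedean norms, see \cite{Fre26}.

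\medskip
\noindent{\bf Structure of the paper.}
Section \ref{s:prelim} collects facts on bases. Section \ref{s:threshold} reformulates $\delta_t$ and constructs minimizers at finite level. Section \ref{s:family} studies the family induced by a minimizer. Section \ref{s:divisorial} constructs divisorial minimizers and proves Theorem \ref{t:main} and Corollary \ref{c:onestep}. Section \ref{s:sharp} proves Proposition \ref{p:sharp}.

\section{Preliminaries}\label{s:prelim}

\subsection*{Notation and conventions}
We follow \cite{KM98,Kol13} for singularities of pairs. A sub-pair may have negative coefficients. Log resolutions, Bertini's theorem, Kawamata--Viehweg vanishing and their standard consequences hold for excellent $\bQ$-schemes; see \cite{LM22,Mur21}.

A \emph{family of log Fano pairs} $(X,B)\to C$ is a flat projective morphism with geometrically connected fibers, together with an effective $\bQ$-divisor $B$, such that $(X,B+X_0)$ is plt and $L=-K_X-B$ is ample. We fix such a family, of relative dimension $n\ge 1$. Its special fiber is geometrically integral.

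Fix $r_0>0$ such that $r_0B$ is integral, $r_0L$ is very ample, and its section ring is generated in degree one. The letter $m$ always denotes a multiple of $r_0$. We set
\[
\cR_m=H^0(X,mL),\qquad V_m=\cR_m\otimes_RK,\qquad N_m=\dim V_m.
\]
By vanishing, $\cR_m/\pi\cR_m=H^0(X_0,mL_0)$. We write $\val$ for the valuation of $K$ with $\val(\pi)=1$, and put $R_d=R[\pi^{1/d}]$ and $K_d=K(\pi^{1/d})$.

A divisor on $X_K$ is identified with its closure in $X$. The \emph{divisor of a basis} $(s_i)$ of $V_m$ is the divisor $\frac1{mN_m}\sum\dv(s_i)$ on $X_K$. Since $X_0$ is irreducible, its closure is $\bQ$-linearly equivalent to $L$.

\subsection{Invariants of valuations}\label{ss:invariants}
Let $u$ be a valuation on $X$ with finite log discrepancy. For $s\in V_m$ we define $u(s)$ by viewing $s$ as a rational section of $mL$ on $X$. The images of the modules $\{s\in\cR_m\mid u(s)\ge\la\}$ filter $H^0(X_0,mL_0)$. If $\la_{m,1},\dots,\la_{m,N_m}$ are the jumping numbers, we put
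\[
S_m(u)=\frac1{mN_m}\sum_i\la_{m,i},\qquad T(u)=\sup_{m,i}\frac{\la_{m,i}}{m}.
\]
The same formula defines $S_m(\cF)$ for a filtration $\cF$ of any section ring.

\begin{prop}\label{p:basic}\hfill
\begin{enumerate}
\item The limit $S(u)=\lim S_m(u)$ exists, and $0\le S_m(u)\le T(u)\le(n+1)S(u)<\infty$. Moreover, $S_m(u)$ is the maximum of $u(D)$ over the divisors $D$ of $R$-bases of $\cR_m$.
\item Fix a geometrically integral polarized variety and $\ve>0$. For $m\gg0$, we have $S_m(\cF)\le(1+\ve)S(\cF)$ for all linearly bounded multiplicative filtrations $\cF$ of its section ring with nonnegative jumping numbers.
\item We have $\delta_0=\delta(X_0,B_0)>0$. The invariant $\min\{1,\delta\}$ of a log Fano pair does not change under field extensions.
\end{enumerate}
\end{prop}

\begin{proof}
See \cite[Propositions 2.3, 2.4, 2.17 and Lemmas 3.2, 3.9, 3.16]{BLXZ25}. Part (2) is due to \cite[Corollary 2.10]{BJ20}.
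\end{proof}

Let $\cV$ be the set of valuations $v=\frac1d\ord_E$, where $E$ is a vertical divisor and $d=\ord_E(X_0)$. We write $A(v)=A_{X,B+X_0}(v)\ge0$. The element $v_0=\ord_{X_0}$ has $A(v_0)=S_m(v_0)=0$.

A sub-pair $(X,\Delta)$ whose log discrepancy is nonnegative on $\cV$ is lc. Indeed, on a log resolution every horizontal component meets a vertical one. If the former had negative log discrepancy, so would a suitable weighted blowup of the intersection.

\subsection{Orthogonal bases}
Let $v\in\cV$. A basis $(s_i)$ of $V_m$ is \emph{$v$-orthogonal} if $v(\sum c_is_i)=\min_i(\val(c_i)+v(s_i))$ for all $c_i\in K$. We write $\det(s)$ for its determinant with respect to an $R$-basis of $\cR_m$.

\begin{lem}\label{l:orth}
Let $v,w\in\cV$.
\begin{enumerate}
\item Some $R$-basis of $\cR_m$ is $v$-orthogonal. The space $V_m$ has a $v$-orthogonal basis that is also $w$-orthogonal, and one that is adapted to any given flag.
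\item Every basis $(s_i)$ of $V_m$ satisfies $\sum v(s_i)\le mN_mS_m(v)+\val\det(s)$, with equality if it is $v$-orthogonal.
\item If $D$ is the divisor of a $v$-orthogonal basis, then $w(D)-v(D)\le S_m(w)-S_m(v)$, with equality if the basis is also $w$-orthogonal.
\end{enumerate}
\end{lem}

\begin{proof}
Take a basis of $H^0(X_0,mL_0)$ compatible with the filtration induced by $v$, with orders $\la_i$. Lift it to $e_i\in\cR_m$ with $v(e_i)=\la_i$. If $(e_i)$ is not orthogonal, there is a combination $s=\sum c_ie_i\neq0$ whose nonzero terms all have the same value $\la<v(s)$. We may assume that $\min\val(c_i)=0$. Then $s|_{X_0}$ has order exactly $\la$, a contradiction. So $v$ defines a diagonalizable norm, and the rest of (1) is standard for such norms \cite[Section 1]{BE21}.

For (2), write $s_i=\sum c_{ij}e_j$. Then $\val(c_{ij})\ge v(s_i)-\la_j$, and expanding the determinant gives the inequality. If $(s_i)$ is orthogonal, we may exchange the two bases and obtain equality. Part (3) follows from (2), as $mN_m(w(D)-v(D))=\sum(w(s_i)-v(s_i))$.
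\end{proof}

For positive multiples $j\le m$ of $r_0$, put
\[
\theta_{m,j}=\frac{j}{mN_m}\sum_{1\le i\le m/j}N_{m-ij},\qquad \theta_m=\theta_{m,r_0}.
\]
For fixed $j$ these numbers tend to $\int_0^1(1-x)^n\,dx=\frac1{n+1}$. If $0\ne s\in V_j$, the divisor $D$ of a basis adapted to the flag formed by the subspaces $s^iV_{m-ij}\subset V_m$ satisfies
\begin{equation}\label{e:theta}
D\ge\frac{\theta_{m,j}}{j}\dv(s).
\end{equation}

\subsection{Equivariance at finite level}
The next lemma lets us work over an arbitrary residue field and pass through a ramified base change.

\begin{lem}\label{l:equivariant}
Let $(Z,\Delta)$ be a log Fano pair over $k$ with an action of $\mu_d$. Let $M\sim_\bQ-m(K_Z+\Delta)$ be a linearized $\bQ$-Cartier divisorial sheaf, and $0\ne W\subset H^0(Z,M)$ an invariant subspace. For a basis $(s_i)$ put $D=\frac1{m\dim W}\sum\dv(s_i)$. Let $0<c\le1$. If $(Z,\Delta+cD)$ is lc for every eigenbasis of $W$, then $(Z_{\bar k},\Delta_{\bar k}+cD)$ is lc for every basis of $W_{\bar k}$.
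\end{lem}

\begin{proof}
We work over $\bar k$, where $\Gamma=\mu_d(\bar k)\rtimes\mathrm{Gal}(\bar k/k)$ acts. The divisors $D$ form a bounded family, so their log canonical thresholds have a minimum $\delta\in\bQ_{>0}\cup\{\infty\}$. Suppose that $\delta<c$.

For a divisorial valuation $u$ let $S_W(u)=\max_Du(D)$. This maximum is attained exactly by the bases compatible with $u$, and $A_{Z,\Delta}(u)\ge\delta S_W(u)$. Let $\mathcal{C}$ be the set of $u$ with $S_W(u)=1$ and $A_{Z,\Delta}(u)=\delta$. It is nonempty and $\Gamma$-invariant.

Let $u_1,u_2\in\mathcal{C}$. Choose a basis compatible with both, and write $D_i=\dv(s_i)$, $a_i=u_1(D_i)$ and $b_i=u_2(D_i)$. These numbers are rational. We claim that there is $u'\in\mathcal{C}$, compatible with this basis, such that $u'(D_i)=\frac12(a_i+b_i)$.

Both $u_1$ and $u_2$ are lc places of the lc pair $(Z,\Delta+\delta D)$, and $\delta<1$. Let $H$ be a general sufficiently ample divisor containing the two centers. For $0<\eta'\ll\eta\ll1$, the non-klt locus of $(Z,\Delta+(\delta-\eta')D+\eta H)$ is their union. By the Koll\'ar--Shokurov connectedness theorem, the two centers have a common point $p$. For a sufficiently divisible $\ell$, consider the ideal
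\[
\fa=\sum_{a_i+b_i>0}\fa_i,\qquad \fa_i=\cO_Z\Big(-\frac{\ell}{a_i+b_i}D_i\Big).
\]
We use the summation formula for multiplier ideals \cite{Tak06,JM08},
\[
\cJ(Z,\Delta,\fa^{\la})=\sum_{\sum\la_i=\la}\cJ\Big(Z,\Delta,\prod\fa_i^{\la_i}\Big).
\]
(The proof in \cite{JM08} needs only local vanishing and allows a boundary; the formula is used in this way in \cite[Theorem 3.11]{XZ21} and \cite[Lemma 3.14]{BLXZ25}.) If $\lct_p(\fa)>2\delta/\ell$, it gives $\la_i\ge0$ with $\sum\la_i=2\delta$ such that $(Z,\Delta+\sum\frac{\la_i}{a_i+b_i}D_i)$ is klt at $p$. Adding the log discrepancies of $u_1$ and $u_2$ for this pair gives $2\delta-\sum\la_i>0$, which is false. Hence some divisorial $u'$ has $A_{Z,\Delta}(u')=\delta$ and $u'(\fa)\ge\ell/2$. Then $u'(D_i)\ge\frac12(a_i+b_i)$ for all $i$. Since $S_W(u')\le1$, these are equalities and the claim follows.

Let $\|u\|^2$ be the sum of the squares of the jumping numbers of $u$ on $W_{\bar k}$. Given $\ve>0$, choose $u\in\mathcal{C}$ with $\|u\|^2<\inf_{\mathcal{C}}\|\cdot\|^2+\ve^2/4$. Apply the claim to $u$ and $gu$, for $g\in\Gamma$. The parallelogram law gives $\sum(a_i-b_i)^2<\ve^2$, so $|u-gu|<\ve$ on $W_{\bar k}\setminus0$. Therefore the $\Gamma$-invariant filtration $\cF^\la=\bigcap_g\{gu\ge\la\}$ satisfies
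\[
\{u\ge\la+\ve\}\subset\cF^\la\subset\{u\ge\la\}.
\]
By Galois descent, $\cF$ is compatible with an eigenbasis of $W$. The divisor of this basis has $u(D)\ge1-\ve/m$. For small $\ve$ we get $c\,u(D)>\delta=A_{Z,\Delta}(u)$, contrary to the hypothesis.
\end{proof}

\section{Relative stability threshold}\label{s:threshold}

In this section we restate the definition of $\delta_t$ as a minimization problem on $\cV$, and solve that problem at finite level.

\subsection{Legendre transform}
For $\gamma>0$, define functions on $\cV$ and a number $\tau(\gamma)\in[0,\infty]$ by
\[
\beta_\gamma=A-\gamma S,\qquad\beta_{\gamma,m}=A-\gamma S_m,\qquad\tau(\gamma)=-\inf_{\cV}\beta_\gamma.
\]
As a supremum of nondecreasing affine functions, $\tau$ is nondecreasing and left continuous.

\begin{lem}\label{l:legendre}
We have $\delta_t\ge\gamma$ if and only if $\tau(\gamma)\le t$. The set $\cV$, the functions $A$ and $S$ on it, and the thresholds $\delta_t$ do not change when $R$ is completed. Moreover, $\delta_t\le\hd$.
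\end{lem}

\begin{proof}
The condition $\tau(\gamma)\le t$ says that $A+t\ge\gamma S$ on $\cV$, so it follows from $\delta_t\ge\gamma$. Conversely, assume it and fix $\gamma'<\gamma$. By Proposition \ref{p:basic}(2), $A+t\ge\gamma'S_m$ on $\cV$ for $m\gg0$. So $(X,B+(1-t)X_0+\gamma'D)$ is lc for the divisor $D$ of every $R$-basis of $\cR_m$. Hence $A_{X,B+(1-t)X_0}\ge\gamma'S_m$ on all valuations with finite log discrepancy. Now let $m\to\infty$ and $\gamma'\to\gamma$.

A vertical divisor is extracted by blowing up an ideal that contains a power of $\pi$. These ideals are the same on $X$ and on $X_{\widehat R}$, and $X_{\widehat R}\to X$ is a regular morphism. This identifies the vertical divisors, their log discrepancies, and the filtrations that they induce on $X_0$. The first assertion then identifies the thresholds. Finally, a horizontal divisor filters $\cR_m$ by saturated submodules, so its relative $S$-invariant is its $S$-invariant on the generic fiber. Applied over $\widehat R$, this gives $\delta_t\le\hd$.
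\end{proof}

\subsection{Minimizers at finite level}
Assume now that $R=k[\![\pi]\!]$. Let $\hd_m$ be the infimum of $\lct(X_K,B_K;D)$ over the divisors $D$ of bases of $V_m$. By Proposition \ref{p:basic}(2), $\liminf\hd_m\ge\hd$.

\begin{prop}\label{p:finitelevel}
If $\gamma$ is rational and $0<\gamma<\hd_m$, then $\beta_{\gamma,m}$ attains a minimum on $\cV$.
\end{prop}

\begin{proof}
Let $P\cong\mathrm{GL}_{N_m,R}$ be the scheme of bases of $\cR_m$. Let $P_q$ be its jet scheme, the affine $k$-variety with $P_q(k')=P(k'[\pi]/\pi^q)$ for field extensions $k'/k$. For $g\in P(k'[\![\pi]\!])$, let $f_g$ be the product of the elements of the basis $g$. Fix a rational $\gamma'\in(\gamma,\hd_m)$, and put $a=\gamma/(mN_m)$ and $a'=\gamma'/(mN_m)$. We must show that $a\,v(f_g)-A(v)$ attains a maximum on $P(R)\times\cV$. For $b\in\{a,a'\}$ set
\[
h_q(g;b)=\sup_v\big(b\min\{v(f_g),q\}-A(v)\big),
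\]
where $v$ runs through the normalized vertical divisorial valuations on $X_{k'[\![\pi]\!]}$. This depends only on the image of $g$ in $P_q$. It is attained by a component of the special fiber of any log resolution of $(X,B+X_0)_{k'[\![\pi]\!]}$ and of the ideal $(f_g,\pi^q)$.

\medskip
\noindent\emph{Step 1: $h_q(\,\cdot\,;b)$ is a constructible function on $P_q$.}
Let $U\subset P_q$ be smooth, irreducible and locally closed. Take a log resolution $\mathcal{Y}$ of $(X,B+X_0)\times_kU$ and of the universal ideal $(f,\pi^q)$. The strata contained in $\{\pi=0\}$ are of finite type over $k$. After shrinking $U$, they are smooth and surjective over $U$, and their images in $X_0\times U$ are flat over $U$. A point of $U(k')$ defines a morphism $X_{k'[\![\pi]\!]}\to X\times_kU$. The pullback of $\mathcal{Y}$ along it is regular with snc boundary along its special fiber, and hence everywhere by properness. It is a log resolution with the same multiplicities and log discrepancies as $\mathcal{Y}$. So $h_q$ is constant on $U$, and we conclude by Noetherian induction.

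\medskip
\noindent\emph{Step 2: if $g\in P(R)$ and $v\in\cV$ satisfy}
\begin{equation}\label{e:far}
A(v)\le a\,v(f_g)\quad\text{and}\quad v(f_g)\ge q,
\end{equation}
\emph{then $h_q(g;a')\ge(a'-a)q$.}
Take a log resolution of $(X,B+X_0+a\dv f_g)$ that extracts $v$. By the connectedness theorem \cite[Theorem 5.48]{KM98}, the strict transform of $X_0$ is joined to the divisor of $v$ by a chain of components with log discrepancy $\le0$. The function $\psi(u)=u(f_g)-q\,u(\pi)$ is negative at the first member of the chain and nonnegative at the last. So it vanishes at a nontrivial monomial valuation $u$, with integer weights, along two consecutive members. We have $A(u)\le a\,u(f_g)=aq\,u(\pi)$. As $(X_K,B_K)$ is klt, this forces $u(\pi)>0$. After rescaling, $u\in\cV$, $u(f_g)=q$ and $A(u)\le aq$, as required.

\medskip
\noindent\emph{Step 3: for $q\gg0$, no pair $(g,v)$ satisfies \eqref{e:far}.}
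The locus in $P_K$ where $(X_K,B_K+a'\dv f)$ is not lc is closed. It has no $K$-point, as $\gamma'<\hd_m$. So its closure $\Lambda\subset P$ has no $R$-point. By Greenberg's theorem \cite{Gre66}, $\Lambda(R/\pi^{q_0})=\emptyset$ for some $q_0$.

For $q\ge q_0$, let $Z_q\subset P_q$ be the set of jets that do not factor through $\Lambda$ modulo $\pi^{q_0}$ and that satisfy $h_p(\,\cdot\,;a')\ge(a'-a)p$ for all $p\le q$. It is constructible by Step 1. If the assertion fails, then every $Z_q$ is nonempty by Step 2. The preimages of the $Z_q$ in the affine scheme $\varprojlim P_q$ are then nested, nonempty and constructible, so they have a common point. This point gives $g\in P(k'[\![\pi]\!])$ such that $a'v(f_g)-A(v)$ is not bounded above. But $g$ does not factor through $\Lambda$, so $(X,B+a'\dv f_g)$ is lc over $k'(\!(\pi)\!)$. A log resolution then shows that $a'v(f_g)-A(v)$ is bounded above, a contradiction.

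\medskip
Fix $q$ as in Step 3. For $g\in P(R)$ the supremum of $a\,v(f_g)-A(v)$ over $\cV$ is nonnegative, because of $v_0$. Hence it equals $h_q(g;a)$ and is attained. By Step 1 it takes only finitely many values as $g$ varies.
\end{proof}

\section{Log Fano family induced by a minimizer}\label{s:family}

In this section $R$ need not be complete. Our goal is the following result. The lemmas leading to it also apply at finite level, which we will need in Section \ref{s:divisorial}.

\begin{thm}\label{t:family}
Let $0<\gamma<\frac{n+1}{n}$ be real, and suppose that $v=\frac1d\ord_E$ minimizes $\beta_\gamma$ on $\cV$. Then $(X_K,B_K)\times_KK_d$ extends to a family of log Fano pairs $(X',B')\to C_d$ such that $\ord_{X'_0}$ restricts to $\ord_E$ and $\delta(X'_0,B'_0)\ge\min\{\gamma,n+1-n\gamma\}$.
\end{thm}

\subsection{Birational models}
For $v=\frac1d\ord_E\in\cV$, put
\[
\cR^v=\bigoplus_m\{s\in V_m\mid v(s)\ge0\}.
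\]
We call $v$ \emph{finitely generated} if some Veronese subalgebra of $\cR^v$ is finitely generated over $R$.

\begin{lem}\label{l:fg}
Let $G\sim_\bQ aL$ be an effective horizontal $\bQ$-divisor with $a<1$. If
\[
\inf_{w\in\cV}\big(A(w)-w(G)\big)>A(v)-v(G)-\tfrac1d,
\]
then $v$ is finitely generated.
\end{lem}

\begin{proof}
Let $b$ be a rational number strictly between the two sides. The sub-pair with boundary $B+G+(1+b)X_0$ is lc, and $E$ has log discrepancy less than $1$ for it. For a small rational $\eta>0$, put $\Delta=B+(1-\eta)(G+(1+b)X_0)$. Then $(X,\Delta)$ is a klt sub-pair, $A_{X,\Delta}(E)<1$, and $-K_X-\Delta\sim_\bQ a'L$ with $a'>0$.

Let $\mu\colon Y\to X$ be a log resolution of $(X,B+G+X_0)$ that extracts $E$, and write $K_Y+\Delta_Y=\mu^*(K_X+\Delta)$. Let $F_i$ be the components of $Y_0$ other than $E$. Choose an effective $\bQ$-divisor $F$, supported on the $F_i$ and the horizontal exceptional divisors, such that each $F_i$ has positive coefficient $f_i$ and all coefficients of $\Delta_Y+F$ lie in $[0,1)$. For a rational $\ve>0$ and a general $M\sim_\bQ(a'+\ve)\mu^*L$, the pair $(Y,\Delta_Y+F+M)$ is klt with big boundary, and
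\[
K_Y+\Delta_Y+F+M\sim_\bQ F+\ve\mu^*L.
\]
The section ring of this divisor is finitely generated by \cite{BCHM10}, in the form of \cite[Theorem B]{LM22}.

For sufficiently divisible $m$, the module $H^0(Y,m\mu^*L+\frac m\ve F)$ consists of the $s\in V_m$ with $v(s)\ge0$ and $\ord_{F_i}(s)\ge-mf_i/\ve$ for all $i$. But $v(s)\ge0$ implies $v_0(s)\ge-mT(v)$, and hence $\ord_{F_i}(s)\ge-mT(v)\ord_{F_i}(\pi)$. So for small $\ve$ the conditions along the $F_i$ are automatic, and this module is $\cR^v_m$.
\end{proof}

The divisors to which we apply this come from the next lemma.

\begin{lem}\label{l:G}
Given $v\in\cV$, $m>0$ and a rational $\gamma>0$, there is a basis of $V_m$, with divisor $D$, and a $\bQ$-divisor $0\le G\le\gamma D$ such that $G\sim_\bQ\gamma(1-\theta_m)L$ and
\[
\big(A(w)-w(G)\big)-\big(A(v)-v(G)\big)\ge\beta_{\gamma,m}(w)-\beta_{\gamma,m}(v)\quad\text{for all }w\in\cV.
\]
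\end{lem}

\begin{proof}
Choose $h\in\cR_{r_0}$ with $v(h)=0$, and put $H=\frac1{r_0}\dv(h)$. By Lemma \ref{l:orth}(1) and \eqref{e:theta}, some $v$-orthogonal basis has $D\ge\theta_mH$. Take $G=\gamma(D-\theta_mH)$ and apply Lemma \ref{l:orth}(3).
\end{proof}

Note that $\gamma(1-\theta_m)<1$ for $m\gg0$ when $\gamma<\frac{n+1}{n}$.

\subsection{Change of model}
Let $v$ be finitely generated, and set $X^v=\Proj\cR^v$. This scheme is normal, and it is flat and projective over $C$ with generic fiber $X_K$. The radical of $\pi\cR^v$ is the prime ideal spanned by the $s$ with $v(s)>0$, and the local ring of $X^v$ at this prime is the valuation ring of $v$. So $E$ is a divisor on $X^v$, and $X^v_0=dE$.

We write $G^v$ for the closure in $X^v$ of a divisor $G$ on $X_K$. The divisor $-(K_{X^v}+B^v+E)$ agrees with $\cO(1)$ on the generic fiber, and the special fiber is irreducible. Hence it is $\bQ$-Cartier and ample. For $w\in\cV$ put
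\[
A^v(w)=A_{X^v,B^v+E}(w),\qquad\phi(w)=A^v(w)-A(w)+A(v).
\]
Let $G\sim_\bQ L_K$ be effective. Up to multiples of the special fibers, $B+G$ and $B^v+G^v$ are the polar divisors of one rational pluricanonical form, divided by its degree. So the log discrepancies of $(X,B+G+X_0)$ and $(X^v,B^v+G^v+E)$ differ by a constant on $\cV$. Evaluating at $v$, we find
\begin{equation}\label{e:crepant}
A^v(w)-w(G^v)=\big(A(w)-w(G)\big)-\big(A(v)-v(G)\big),
\end{equation}
or equivalently
\begin{equation}\label{e:phi}
w(G^v)=w(G)-v(G)+\phi(w).
\end{equation}
Let $S^v_m(w)$ be the maximum of $w(D^v)$ over the divisors $D$ of $v$-orthogonal bases of $V_m$. By \eqref{e:phi} and Lemma \ref{l:orth},
\begin{equation}\label{e:cocycle}
S^v_m(w)=S_m(w)-S_m(v)+\phi(w).
\end{equation}
In particular, $S^v=\lim S^v_m$ exists. By \eqref{e:theta}, for $0\neq s\in V_j$ and $G=\frac1j\dv(s)$ we have
\begin{equation}\label{e:TS}
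\theta_{m,j}\,w(G^v)\le S^v_m(w),\qquad w(G^v)\le(n+1)S^v(w).
\end{equation}

\begin{lem}\label{l:change}
Let $v\in\cV$ be finitely generated.
\begin{enumerate}
\item If $v$ minimizes $\beta_{\gamma,m}$, then $A^v\ge\min\{\gamma,\gamma-(\gamma-1)/\theta_m\}\,S^v_m$ on $\cV$.
\item If $v$ minimizes $\beta_\gamma$, then $A^v\ge\min\{\gamma,n+1-n\gamma\}\,S^v$ on $\cV$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w\in\cV$. Choose $h\in\cR_{r_0}$ with $v(h)=w(h)=0$, and put $H=\frac1{r_0}\dv(h)$. Then $\phi(w)=w(H^v)$ by \eqref{e:phi}, so $0\le\phi(w)\le S^v_m(w)/\theta_m$ by \eqref{e:TS}. On the other hand, \eqref{e:cocycle} gives
\[
A^v(w)-\gamma S^v_m(w)=\beta_{\gamma,m}(w)-\beta_{\gamma,m}(v)+(1-\gamma)\phi(w).
\]
This proves (1). Letting $m\to\infty$ in the identity and in the bound for $\phi$ proves (2).
\end{proof}

\subsection{Finite base change}\label{ss:basechange}
We call $v=\frac1d\ord_E$ \emph{special} if it is finitely generated and $A^v(w)>0$ for all $w\in\cV\setminus\{v\}$. Since the generic fiber is klt, this means that $(X^v,B^v+E)$ is plt.

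Let $v$ be special, let $X'$ be the normalization of $X^v\times_CC_d$, and let $B'$ be the pullback of $B^v$. At the generic point of $E$ we have $\pi=\xi\varpi^d$, with $\xi$ a unit and $\varpi$ a uniformizer, so there $X'$ is obtained by adjoining $\xi^{1/d}$. Thus $X'\to X^v$ is \'etale in codimension one, and $E$ pulls back to $X'_0$. By \cite[Corollary 2.43]{Kol13}, $(X',B'+X'_0)$ is plt. So $(X',B')\to C_d$ is a $\mu_d$-equivariant family of log Fano pairs, and $\ord_{X'_0}$ restricts to $\ord_E$. We write
\[
(Z,B_Z)=(X'_0,B'_0),\qquad L_Z=-K_Z-B_Z,\qquad v'=\tfrac1d\ord_Z.
\]

Since $Z$ is integral, its function field has the basis $1,\xi^{1/d},\dots,\xi^{(d-1)/d}$ over that of $E$. Hence, for $s_i\in V_m$,
\begin{equation}\label{e:vprime}
v'\Big(\sum_{i=0}^{d-1}\pi^{i/d}s_i\Big)=\min_i\big(\tfrac id+v(s_i)\big).
\end{equation}
Put $\cR'_m=\{s\in V_m\otimes K_d\mid v'(s)\ge0\}$ and $W_m=\cR'_m/\pi^{1/d}\cR'_m$. Then $\dim W_m=N_m$. As $Z$ is a principal prime divisor, $\cR'_m$ is the module of sections of a divisorial sheaf isomorphic to $\cO_{X'}(-m(K_{X'}+B'))$. As $Z$ is normal, $X'$ is regular at the codimension one points of $Z$. So $r_0B_Z$ is integral, and $\bigoplus W_m$ is a graded subring of $\bigoplus H^0(Z,mL_Z)$.

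If $mL_Z$ is Cartier, then
\begin{equation}\label{e:W}
W_m=H^0(Z,mL_Z).
\end{equation}
Indeed, the divisorial sheaf above is Cohen--Macaulay by \cite[Corollary 5.25]{KM98}. Its restriction to $Z$ is therefore $\cO_Z(mL_Z)$, which has no higher cohomology.

\begin{lem}\label{l:fiber}
Let $v$ be special and $0<c\le1$.
\begin{enumerate}
\item If $A^v\ge cS^v_m$ on $\cV$, then $(Z_{\bar k},B_{Z,\bar k}+cD)$ is lc for the divisor $D$ of every basis of $W_m\otimes\bar k$.
\item If $A^v\ge cS^v$ on $\cV$, then $\delta(Z,B_Z)\ge c$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{e:vprime}, an eigenbasis of $W_m$ lifts to an $R_d$-basis of $\cR'_m$ of the form $(\pi^{-v(s_i)}s_i)$ with $s_i\in V_m$. Then $(s_i)$ is a $v$-orthogonal basis. If $D$ is its divisor, the hypothesis shows that $(X^v,B^v+E+cD^v)$ is lc. Pull this pair back to $X'$, restrict it to $Z$ by adjunction, and apply Lemma \ref{l:equivariant}.

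(2) For $w\in\cV$, define a function on $V_m\otimes K_d$ by
\[
\chi\Big(\sum_{i=0}^{d-1}\pi^{i/d}s_i\Big)=\min_i\big(\tfrac id+w(s_i)\big)+m\phi(w).
\]
It satisfies $\chi(ss')\ge\chi(s)+\chi(s')$. By \eqref{e:phi}, \eqref{e:TS} and \eqref{e:vprime}, we have $0\le\chi-v'\le m(n+1)S^v(w)$. So the images of the modules $\{s\in\cR'_m\mid\chi(s)\ge\la\}$ form a linearly bounded multiplicative filtration $\cF$ of $\bigoplus W_m$ with nonnegative jumping numbers. If $(s_i)$ is orthogonal for both $v$ and $w$, the jumping numbers are $w(s_i)-v(s_i)+m\phi(w)$. Thus $S_m(\cF)=S^v_m(w)$.

Fix $\ve>0$. By \eqref{e:W} and Proposition \ref{p:basic}(2), applied to $Z$, we have $S^v_m\le(1+\ve)S^v$ on all of $\cV$ for large and divisible $m$. Now (1) applies with the constant $c/(1+\ve)$. Letting $m\to\infty$ and $\ve\to0$ gives the result.
\end{proof}

\subsection{Bounding the stability threshold}

\begin{proof}[Proof of Theorem \ref{t:family}]
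Choose a rational $\gamma'<\gamma$ close to $\gamma$, and then $m\gg0$, so that
\[
\gamma'(1-\theta_m)<1,\qquad\gamma'S_m\le\gamma S\ \text{ on }\cV,\qquad\eta:=\gamma S(v)-\gamma'S_m(v)<\tfrac1d.
\]
Then $\beta_{\gamma',m}(w)\ge\beta_\gamma(w)\ge\beta_\gamma(v)=\beta_{\gamma',m}(v)-\eta$ for all $w\in\cV$. By Lemmas \ref{l:G} and \ref{l:fg}, $v$ is finitely generated. By Lemma \ref{l:change}(2), $A^v\ge cS^v$ with $c=\min\{\gamma,n+1-n\gamma\}\in(0,1]$.

If $w\ne v$, the center of $w$ on $X^v$ is a proper closed subset of $E$. By ampleness it lies on some effective horizontal divisor $G^v$ with $G\sim_\bQ L_K$. So $S^v(w)>0$ by \eqref{e:TS}. Therefore $v$ is special, and Lemma \ref{l:fiber}(2) completes the proof.
\end{proof}

\section{Divisorial minimizers}\label{s:divisorial}

\subsection{Statement of the result}

\begin{thm}\label{t:finite}
For every $0<\gamma_2<\frac{n+1}{n}$ there is a finite set $\Sigma\subset\cV$, on which $S$ takes rational values, such that
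\[
\inf_{\cV}\beta_\gamma=\min_\Sigma\beta_\gamma\qquad\text{for all real }0<\gamma\le\min\{\gamma_2,\hd\}.
\]
\end{thm}

By Lemma \ref{l:legendre}, we may assume in the proof that $R=k[\![\pi]\!]$. We fix $0<\gamma_1<\min\{\gamma_2,\delta_0\}$, and let $\Gamma$ be the set of rational $\gamma\in[\gamma_1,\gamma_2]$ with $\gamma<\hd$.

\subsection{Boundedness}

\begin{prop}\label{p:bounded}
There is a positive multiple $r$ of $r_0$ with the following property. For each $\gamma\in\Gamma$ and all $m\gg0$, the function $\beta_{\gamma,m}$ is minimized by a special valuation for which the ring $\bigoplus_jW_{rj}$ is generated by $W_r$.
\end{prop}

\begin{proof}
Take $m$ so large that $\gamma<\hd_m$ and $a:=\gamma(1-\theta_m)<1$.

\medskip
\noindent\emph{Step 1: there is a special minimizer.}
By Proposition \ref{p:finitelevel} there is a minimizer of $\beta_{\gamma,m}$. Let $G$ be the divisor that Lemma \ref{l:G} attaches to it. Then $(X_K,B_K+G)$ is klt, and every minimizer of $w\mapsto A(w)-w(G)$ on $\cV$ also minimizes $\beta_{\gamma,m}$.

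Let $\mu\colon Y\to X$ be a log resolution of $(X,B+G+X_0)$ that has a $\mu$-ample exceptional divisor. The minimum of $A(w)-w(G)$ is attained at a component of $Y_0$. Let $F_i$ be the exceptional prime divisors. Choose small general rational numbers $\ve_i>0$ such that $(1-a)\mu^*L-\sum\ve_iF_i$ is ample, and let $M$ be a general effective $\bQ$-divisor in this class. Put $G^+=G+\mu_*M\sim_\bQ L$, so that $\mu^*G^+=\mu^*G+M+\sum\ve_iF_i$.

As the $\ve_i$ are general, exactly one component of $Y_0$ gives the least value $b$ of $A(w)-w(G^+)$ among the components. Let $v\in\cV$ be its valuation. As the $\ve_i$ are small, $v$ minimizes $A(w)-w(G)$. So $v$ minimizes $\beta_{\gamma,m}$, and it is finitely generated by Lemma \ref{l:fg}. The crepant pullback of $B+G^++(1+b)X_0$ to $Y$ has snc support, with one coefficient equal to $1$ and all others less than $1$. Hence $v$ is the unique minimizer of $A(w)-w(G^+)$ on $\cV$. By \eqref{e:crepant}, $v$ is special.

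\medskip
\noindent\emph{Step 2: the log discrepancies of $(Z,B_Z)$ have a uniform positive lower bound.}
Put $c=\frac12\min\{\gamma_1,n+1-n\gamma_2\}$. For $m\gg0$ we have $A^v\ge cS^v_m$ by Lemma \ref{l:change}(1). Since $N_j$ grows like $j^n$, we can fix a multiple $j$ of $r_0$, independent of $\gamma$ and $m$, such that
\[
N_j\ge2(\la+1)^{n-1},\qquad\text{where }\la=n(n+2)j/c.
\]
For $m\gg0$ we have $\theta_{m,j}\ge\frac1{n+2}$. We now work over $\bar k$. Given $0\ne s\in W_j$, apply Lemma \ref{l:fiber}(1) to a basis of $W_m$ adapted to the subspaces $s^iW_{m-ij}$. As in \eqref{e:theta}, we see that $(Z,B_Z+\frac n\la\dv(s))$ is lc.

Let $F$ be a prime divisor on a resolution $\widetilde Z$ of $Z$, and put $\alpha=A_{Z,B_Z}(F)>0$. Choose $s_0\in W_j$ with least order along $F$. At a general closed point $p\in F$, the functions $s/s_0$ with $s\in W_j$ are regular. Take local coordinates $z_1,\dots,z_n$ at $p$ with $F=\{z_1=0\}$, and let $u$ be the monomial valuation with weights $(1/\alpha,1,\dots,1)$. Then $A_{Z,B_Z}(u)=n$. So $u(s/s_0)\le u(\dv(s))\le\la$ for $s\ne0$, and $W_j$ injects into $\cO_{\widetilde Z,p}/\{u>\la\}$. Counting monomials gives
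\[
N_j\le(\alpha\la+1)(\la+1)^{n-1}.
\]
Hence $\alpha\ge1/\la$.

\medskip
\noindent\emph{Step 3: conclusion.}
The log Fano pairs $(Z,B_Z)_{\bar k}$ are $\frac1\la$-lc, and $r_0B_Z$ is integral. By \cite[Theorem 1.1]{Bir21} the varieties $Z_{\bar k}$ are bounded. So are the pairs, since $B_Z$ has smaller degree than $-K_Z$. Hence the Cartier index of $L_Z$ is bounded \cite[Lemma 2.24]{Bir19}. By effective base point freeness and Castelnuovo--Mumford regularity, there is a uniform $r$ such that $rL_Z$ is Cartier and its section ring is generated in degree one. Now use \eqref{e:W}.
\end{proof}

\subsection{Weights in a fixed embedding}\label{ss:weights}
Fix $r$ as in Proposition \ref{p:bounded}, and put $N=N_r$ and $U=\bigoplus_jV_{rj}$. Let $x=(x_1,\dots,x_N)$ be an $R$-basis of $\cR_r$, and let $a\in\bQ^N$ satisfy $\min a_i=0$. For $e>0$ with $ea\in\bZ^N$, set
\[
y_i=\pi^{-a_i}x_i,\qquad\cA=R_e[y_1,\dots,y_N]\subset U\otimes K_e.
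\]
We call $(x,a)$ \emph{admissible} if $\cA\otimes_{R_e}k$ is geometrically integral. This does not depend on $e$. In this case $\frac1e$ times the $\pi^{1/e}$-adic order on $\cA$ is a valuation of the ring $U$, and it induces a valuation $v_{x,a}\in\cV$. The two take the same values on sections, because an $x_i$ with $a_i=0$ generates $rL$ at the center of $v_{x,a}$. Let $\cV_r\subset\cV$ be the set of all $v_{x,a}$.

The minimizers $v$ of Proposition \ref{p:bounded} lie in $\cV_r$. Indeed, take $x$ to be $v$-orthogonal and put $a_i=v(x_i)$. Then $\cA=\bigoplus\cR'_{rj}$ by Nakayama's lemma.

We next describe admissibility by finitely many equations. Write $\cA\otimes k=k[y]/I$, and let $J$ be the initial ideal of $I$ for the lexicographic order. Its quotient has Hilbert function $j\mapsto N_{rj}$, and there are only finitely many monomial ideals with this property \cite{Mac01}. Let $\cB$ be the set of exponents of the monomials outside $J$, and $\cB_j$ its part of degree $j$. The $y^\nu$ with $\nu\in\cB$ form an $R_e$-basis of $\cA$. So if $(x,a)$ is admissible, the $x^\nu$ with $\nu\in\cB_j$ form a $v_{x,a}$-orthogonal basis of $V_{rj}$. Each minimal generator $y^\mu$ of $J$ gives a relation in $U$ of the form
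\begin{equation}\label{e:relations}
x^\mu=\sum_{\nu\in\cB_{|\mu|}}c_{\mu\nu}x^\nu,\qquad\val(c_{\mu\nu})\ge\langle a,\mu-\nu\rangle,\ \text{ with equality only if }\nu<\mu.
\end{equation}
Let $\ac(c)\in k$ denote the leading coefficient of a Laurent series $c\in K$. Put $g_\mu=y^\mu-\sum\ac(c_{\mu\nu})y^\nu$, where the sum is over the $\nu$ for which equality holds.

Conversely, suppose that relations \eqref{e:relations} hold for one of the finitely many ideals $J$. Then $k[y]/(g_\mu)$ is spanned by the $y^\nu$ with $\nu\in\cB$, and it surjects onto $\cA\otimes k$. Comparing dimensions, we see that
\begin{equation}\label{e:reduction}
\cA\otimes k=k[y]/(g_\mu)
\end{equation}
and that $J$ is the initial ideal.

\begin{lem}\label{l:S}
There are finitely many $m_i\in r\bN$ and $\rho_i\in\bQ$ such that $S=\sum\rho_iS_{m_i}$ on $\cV_r$. Moreover, there are numbers $\ve_m\to0$ such that $|S_m-S|\le\ve_mS$ on $\cV_r$ for large $m\in r\bN$.
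\end{lem}

\begin{proof}
Let $v=v_{x,a}$. By Lemma \ref{l:orth}(2),
\begin{equation}\label{e:Sm}
rjN_{rj}S_{rj}(v)=\sum_{\nu\in\cB_j}\langle a,\nu\rangle-\val\det(x^\nu)_{\nu\in\cB_j}=\tfrac1e\,\mathrm{length}\big(\cA_j/(\cR_{rj}\otimes R_e)\big).
\end{equation}
The schemes $\Proj\cA$ and $X\times_CC_e$ are flat subschemes of $\bP^{N-1}_{R_e}$ with a fixed Hilbert polynomial. By Mumford's regularity bound there is $j_0>0$, independent of $(x,a)$, such that for $j\ge j_0$ the sheaf $\cO(j)$ has no higher cohomology on either, and its modules of sections are $\cA_j$ and $\cR_{rj}\otimes R_e$. For each of the two schemes, \cite[Theorem 4]{KM76} gives canonical isomorphisms
\[
\det R\Gamma(\cO(j))\cong\bigotimes_{i=0}^{n+1}\mathcal{M}_i^{\otimes\binom ji}
\]
that commute with base change. The two schemes have the same polarized generic fiber. Hence \eqref{e:Sm} is a polynomial in $j\ge j_0$ of degree at most $n+1$.

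Put $m_i=r(j_0+i)$ for $0\le i\le n+1$. By Lagrange interpolation, $S_{rj}=\sum\rho_i(j)S_{m_i}$ on $\cV_r$, with coefficients independent of $v$. They converge to rational numbers $\rho_i$, since $jN_{rj}$ is a rational polynomial of degree $n+1$. The last assertion follows from $0\le S_{m_i}\le(n+1)S$.
\end{proof}

To compute log discrepancies, note that $k[y]/J$ has dimension $n+1$. So we can choose indices $i_0,\dots,i_n$, depending only on $J$, such that no monomial in $y_{i_0},\dots,y_{i_n}$ lies in $J$. The Jacobian
\[
\Omega=\sum_{l=0}^n(-1)^lx_{i_l}\,dx_{i_0}\wedge\dots\wedge\widehat{dx_{i_l}}\wedge\dots\wedge dx_{i_n}
\]
is a section of $K_{X_K}+(n+1)rL$ that depends multilinearly on the $x_{i_l}$. Since $B\ge0$, we may view $\Omega^r$ as a section $Q$ of $r(K_{X_K}+B_K)+(n+1)r^2L$. Thus $Q$ is an element of $U$ of degree $(n+1)r-1$, and we write $Q=\sum_{\nu\in\cB}q_\nu x^\nu$.

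\begin{lem}\label{l:A}
Let $v\in\cV$ be such that $(x^\nu)_{\nu\in\cB_j}$ is a $v$-orthogonal basis for every $j$, and put $a_i=v(x_i)$. Then
\[
A(v)=\sum_{l=0}^na_{i_l}-\frac1r\min_\nu\big(\val(q_\nu)+\langle a,\nu\rangle\big).
\]
\end{lem}

\begin{proof}
The functions $z_l=x_{i_l}/x_{i_0}$, for $1\le l\le n$, are algebraically independent. They define a generically finite map $X\dashrightarrow\bP^n_R$, and $v$ restricts to a monomial valuation of $K(z_1,\dots,z_n)$. This restriction is an lc place of the pair formed by the coordinate hyperplanes and the special fiber of $\bP^n_R$. Put $\omega=\bigwedge dz_l/z_l=\Omega/(x_{i_0}\cdots x_{i_n})$. The crepant pullback of that pair is $(X,X_0-\dv\omega)$, so $v$ is an lc place of the latter by the Hurwitz formula. Therefore $A(v)=-v(\dv\omega+B)$. Finally, $r(\dv\omega+B)$ is the divisor of the rational section $Q/(x_{i_0}\cdots x_{i_n})^r$ of $-rL$.
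\end{proof}

\subsection{Finiteness}
For $e>0$, let $\cV_{r,e}\subset\cV_r$ be the set of $v_{x,a}$ with $ea\in\bZ^N$.

\begin{prop}\label{p:vertex}
There is $e>0$ such that $\inf_{\cV_r}\beta_\gamma=\inf_{\cV_{r,e}}\beta_\gamma$ whenever the left side is finite.
\end{prop}

\begin{proof}
Let $(x,a)$ be admissible, with $J$, $c_{\mu\nu}$ and $q_\nu$ as above. Let $\nu_0$ attain the minimum in Lemma \ref{l:A}. Consider the following affine functions of $b\in\bR^N$, where zero coefficients $c_{\mu\nu}$ and $q_\nu$ are omitted:
\[
b_i,\qquad\val(c_{\mu\nu})-\langle b,\mu-\nu\rangle,\qquad\val(q_\nu/q_{\nu_0})+\langle b,\nu-\nu_0\rangle.
\]
They are nonnegative at $a$. Let $\sigma$ be the polyhedron where those that vanish at $a$ vanish and the others are nonnegative. Let $\sigma^\circ\subset\sigma$ be the subset where the others are positive. Then $a\in\sigma^\circ$, the rational points of $\sigma^\circ$ are dense in $\sigma$, and $\min b_i=0$ on $\sigma$.

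The constant terms of these functions are integers, and their linear parts lie in a finite subset of $\bZ^N$ that is independent of $(x,a)$. By Cramer's rule, there is $e$, independent of $(x,a)$, such that the vertices of $\sigma$ lie in $\frac1e\bZ^N$.

For $b\in\sigma$, define a function on $U\otimes\overline K$ by
\[
\chi_b\Big(\sum_{\nu\in\cB}c_\nu x^\nu\Big)=\min_\nu\big(\val(c_\nu)+\langle b,\nu\rangle\big).
\]
If $b\in\sigma^\circ$ is rational, then \eqref{e:relations} holds for $b$, with the same polynomials $g_\mu$ as for $a$. By \eqref{e:reduction}, $(x,b)$ is admissible and $\chi_b$ is a valuation. By continuity, $\chi_b$ is a valuation for every $b\in\sigma$.

Now let $b\in\sigma$ be any rational point, with $e'b\in\bZ^N$. The ring $\{\chi_b\ge0\}\subset U\otimes K_{e'}$ contains the $\pi^{-b_i}x_i$ and is spanned by monomials in them. So it is the algebra $\cA$ of $(x,b)$. Its reduction is geometrically integral, because $\chi_b$ is a valuation over $\overline K$. Thus $(x,b)$ is admissible, and the $x^\nu$ are $v_{x,b}$-orthogonal.

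By Lemmas \ref{l:orth}(2), \ref{l:S} and \ref{l:A}, the function $b\mapsto\beta_\gamma(v_{x,b})$ is affine on the rational points of $\sigma$. It is bounded below by assumption, and $\sigma\subset\bR^N_{\ge0}$ contains no line. So it attains its minimum at a vertex.
\end{proof}

\begin{prop}\label{p:semilinear}
For every $e>0$ there is a finite set $\Sigma\subset\cV_{r,e}$ such that $\inf_{\cV_{r,e}}\beta_\gamma=\min_\Sigma\beta_\gamma$ whenever the left side is finite.
\end{prop}

\begin{proof}
We use two results from logic. Consider $K=k(\!(\pi)\!)$, the field $k$ and the ordered group $\bZ$ as a first order structure, with the maps $\val$ and $\ac$. By Pas's quantifier elimination \cite[Theorem 4.1]{Pas89}, a subset of $\bN^2$ that is definable with parameters in this structure is definable in $(\bZ,+,<)$. By \cite{GS66}, it is then a finite union of sets of the form $p+\bN p_1+\dots+\bN p_l$.

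By Lemmas \ref{l:S} and \ref{l:A} and by \eqref{e:Sm}, there is an integer $M>0$ such that
\[
\Pi=\{(MS(v),MA(v))\mid v\in\cV_{r,e}\}\subset\bN^2.
\]
We check that $\Pi$ is definable. Take a disjunction over the finitely many $J$, and quantify over the matrix of $x$ in $\mathrm{GL}_N(R)$, the vector $ea\in\bN^N$, and the coefficients $c_{\mu\nu},q_\nu\in K$. The identities in \eqref{e:relations} and the identity $Q=\sum q_\nu x^\nu$ take place in finitely many spaces $V_m$, so they are polynomial equations over $K$. The condition $\min a_i=0$ and the inequalities in \eqref{e:relations} are conditions in $\bZ$. By \eqref{e:reduction} and \cite[9.7.7]{EGA}, admissibility is a constructible condition on the coefficients of the $g_\mu$. Finally, \eqref{e:Sm} and Lemmas \ref{l:S} and \ref{l:A} express $S$ and $A$ by linear forms and minima in $a$ and in the valuations of polynomials in these variables.

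So $\Pi$ is a finite union as above. A linear function that is bounded below on $p+\sum\bN p_i$ has its minimum at $p$. We let $\Sigma$ consist of one valuation for each of the finitely many points $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:finite}]
Let $\gamma\in\Gamma$. We first show that
\begin{equation}\label{e:enough}
\inf_{\cV}\beta_\gamma=\inf_{\cV_r}\beta_\gamma>-\infty.
\end{equation}
Choose rational numbers $\gamma<\gamma'<\gamma''<\hd$. By Lemma \ref{l:S}, there is $m'\in r\bN$ such that $\gamma''<\hd_{m'}$ and $\gamma'S\le\gamma''S_{m'}$ on $\cV_r$. By Proposition \ref{p:finitelevel}, there is then a constant $M$ with $\beta_{\gamma'}\ge-M$ on $\cV_r$.

For large $m\in r\bN$, Proposition \ref{p:bounded} gives $v_m\in\cV_r$ that minimizes $\beta_{\gamma,m}$ on $\cV$. Comparing with $v_0$, we get
\[
0\ge\beta_{\gamma,m}(v_m)\ge-M+\big(\gamma'-(1+\ve_m)\gamma\big)S(v_m).
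\]
So $S(v_m)$ is bounded, and $\beta_{\gamma,m}(v_m)-\beta_\gamma(v_m)\to0$ by Lemma \ref{l:S}. For any $w\in\cV$ it follows that
\[
\beta_\gamma(w)=\lim\beta_{\gamma,m}(w)\ge\limsup\beta_\gamma(v_m)\ge\inf_{\cV_r}\beta_\gamma\ge-M.
\]
This proves \eqref{e:enough}.

Take $e$ from Proposition \ref{p:vertex} and $\Sigma$ from Proposition \ref{p:semilinear}, and add $v_0$ to $\Sigma$. Then $S$ is rational on $\Sigma$, and $\tau(\gamma)=-\min_\Sigma\beta_\gamma$ for $\gamma\in\Gamma$. Since $\tau$ is left continuous, the same holds for all real $\gamma_1<\gamma\le\min\{\gamma_2,\hd\}$. For $\gamma\le\gamma_1<\delta_0$ both sides vanish.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $\Sigma$ from Theorem \ref{t:finite} with $\gamma_2=\gamma$. Let $0<\gamma'\le\min\{\gamma,\hd\}$. By Lemma \ref{l:legendre}, $\delta_t\ge\gamma'$ if and only if $A(v)+t\ge\gamma'S(v)$ for all $v\in\Sigma$. Elements with $S(v)=0$ impose no condition, and $\delta_t\le\hd$. This gives the formula in (1). If $\hd<\frac{n+1}{n}$, taking $\gamma>\hd$ shows that $t_\infty<\infty$.

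Suppose that $t>0$ and $\delta_t<\gamma<\frac{n+1}{n}$. If $t\le t_\infty$, then $\delta_s<\hd$ for $s<t$, so $\delta_s$ is computed by one of the $E_i$. By continuity of the formula, so is $\delta_t$. Conversely, if a vertical divisor computes $\delta_t$, it shows that $\delta_s<\delta_t\le\hd$ for all $s<t$. Hence $t\le t_\infty$.

For (2), put $\gamma=\delta_t$ and $v=\frac1d\ord_E$. Then $\beta_\gamma\ge-t$ on $\cV$, with equality at $v$. So Theorem \ref{t:family} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:onestep}]
By Proposition \ref{p:basic}(3), $\gamma_*=\min\{1,\hd\}$. By Theorem \ref{t:main}(1), applied with some $\gamma>1$, the function $\delta_t$ increases continuously and strictly until it reaches $\gamma_*$, at a finite time $t_*\le t_\infty$. For $0<t\le t_*$ we have $\delta_t\le1$, so Theorem \ref{t:main} gives the divisors and the inequality $\delta(X'_0,B'_0)\ge\delta_t$. Lemma \ref{l:legendre} for the new family and Proposition \ref{p:basic}(3) give $\min\{1,\delta(X'_0,B'_0)\}\le\gamma_*$, so equality holds at $t_*$. If $\gamma_*=1$, then $t_*=\tau(1)=-\min_\Sigma\beta_1$ is rational.
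\end{proof}

\section{Sharpness}\label{s:sharp}

\begin{proof}[Proof of Proposition \ref{p:sharp}]
Fix rational numbers $0<\gamma_0<\min\{1,\gamma\}$ and $0<\ell<\frac1{2(\gamma+1)}$, and an integer $q\ge2(n+1)$. Put $\sigma=\frac{n\ell}{n+1}$ and
\[
b_0=1-\ell+\gamma_0\sigma,\qquad b_1=(\gamma-\gamma_0)\sigma,\qquad b_2=n-\gamma\sigma.
\]
These numbers are positive and their sum is $n+1-\ell$. On $X=\bP^n_R$ consider
\[
B=\frac1q\sum_{j=0}^2b_jF_j,\qquad F_j=\{\pi^{jq}z_0^q+z_1^q+\dots+z_n^q=0\}.
\]
Then $L=\cO(\ell)$, and the generic fiber is klt because the $F_{j,K}$ are smooth and $\sum b_j/q\le\frac12$. For rational $\rho\ge0$, let $v_\rho\in\cV$ be the monomial valuation with $v_\rho(z_i/z_0)=\rho$ for $i\ge1$. Then
\[
S(v_\rho)=\sigma\rho,\qquad A(v_\rho)=n\rho-b_1\min\{\rho,1\}-b_2\min\{\rho,2\}.
\]
The second function has slopes $\gamma_0\sigma$, $\gamma\sigma$ and $n$ on $[0,1]$, $[1,2]$ and $[2,\infty)$.

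We show that only these valuations matter. Given $w\in\cV$, put $\rho=\max\{0,\min_{i\ge1}w(z_i/z_0)\}$, and extend $w$ to a base change $C_e$ with $e\rho\in\bZ$. Let $P$ be the projective space over $C_e$ with coordinates $(z_0:\pi^{-\rho}z_1:\dots:\pi^{-\rho}z_n)$, and put $\alpha=A_{P,P_0}(w)$. Then $\alpha\ge0$, with equality only for $w=v_\rho$. The center of $w$ on $P$ is not the point $o=(1:0:\dots:0)$, and if $\rho>0$ it is not contained in $\{z_0=0\}$. Hence $A_{X,X_0}(w)=n\rho+\alpha$. At the generic point of the center, the strict transform of $F_j$ is either absent or meets $P_0$ in a smooth divisor. So $w(F_j)\le v_\rho(F_j)+\alpha$. As $\delta(\bP^n)=1$, the $S$-invariant of $w$ with respect to $(P,\cO(\ell))$ is at most $\frac{\ell\alpha}{n+1}$. Applying Lemma \ref{l:orth}(2) on $P$ to bases of $\cR_m$, we conclude that
\[
A(w)\ge A(v_\rho)+\frac\alpha2,\qquad S(w)\le S(v_\rho)+\frac{\ell\alpha}{n+1}.
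\]
Thus $(X,B+X_0)$ is plt, and $\beta_{\gamma'}(w)\ge\beta_{\gamma'}(v_\rho)+\frac\alpha4$ for all $\gamma'\le\gamma+1$.

It follows that $\delta_0=\gamma_0$ and that $\tau(\gamma+1)<\infty$, so $\hd\ge\gamma+1$. For $t=b_1$ we have $\delta_t=\gamma$, and both $v_1$ and $v_2$ compute it. For $s$ slightly larger than $t$, the only divisorial minimizer is $v_2$, up to scaling. The models of $v_1$ and $v_2$ are the projective spaces $P$ with $\rho=1$ and $\rho=2$.

On the special fiber of the first model, the boundary has multiplicity $b_2$ at $o$. The order of vanishing at $o$ therefore has $A/S=(n-b_2)/\sigma=\gamma$. On the special fiber of the second, the hyperplane $\{z_0=0\}$ has coefficient $b_0+b_1$. Its log discrepancy is $\frac{\ell}{n+1}(n+1-n\gamma)$, and its $S$-invariant is $\frac\ell{n+1}$. This proves (1), with $v_1$ if $\gamma\le1$ and with $v_2$ if $\gamma\ge1$.

If $\gamma=\frac{n+1}{n}$, the second special fiber is not klt. The valuation $v_2$ has a unique extension to any finite base change, and a family of log Fano pairs is the $\Proj$ of the ring $\cR^v$ attached to the valuation of its special fiber. So $v_2$ comes from no such family, which proves (2).
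\end{proof}

\end{document}
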